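\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Fourier--Mukai partners of rationally connected varieties up to K-equivalence
\footnote{2020 Mathematics Subject Classification. Primary: 14F08, 14E30, 14M22}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cla}[prop]{Claim}
\newtheorem*{mthm}{Main Theorem}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Num}{\operatorname{Num}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
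\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}

\maketitle
\begin{abstract}\noindent
Uehara found arbitrarily large finite sets of rational surfaces which are D-equivalent but pairwise not K-equivalent. We determine the possible numbers of K-equivalence classes for rational varieties of arbitrary dimension. Every positive integer occurs, and infinity does not: mutually D-equivalent smooth projective rationally connected varieties form finitely many K-equivalence classes. The same finiteness holds for threefolds whose canonical divisor is not numerically trivial.
\end{abstract}

\section{Introduction}
Two smooth projective varieties $X$ and $Y$ over $\C$ are \emph{D-equivalent}, or \emph{Fourier--Mukai (FM) partners}, when their bounded derived categories $D(X)$ and $D(Y)$ are equivalent. They are \emph{K-equivalent} when $K_X$ and $K_Y$ become linearly equivalent on a common resolution. Kawamata \cite{Ka02} conjectured that birational FM partners are K-equivalent, and that a variety has finitely many FM partners. Both statements fail for rational varieties, the first by Uehara \cite{Ue04} and the second by Lesieutre \cite{Le15}. We show that the two failures cannot be combined, and we find exactly which numbers of K-equivalence classes occur.

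\begin{mthm}
\begin{enumerate}
\item
For every positive integer $N$, there is a smooth projective rational variety whose FM partners are all rational and form exactly $N$ K-equivalence classes.
\item
Let $X$ be a smooth projective rationally connected variety of any dimension. Then the rationally connected FM partners of $X$, in particular the FM partners birational to $X$, form finitely many K-equivalence classes.
\item
Let $X$ be a smooth projective threefold. Then the FM partners birational to $X$ form finitely many K-equivalence classes. If $K_X\not\equiv 0$, the same holds for all FM partners of $X$.
\end{enumerate}
\end{mthm}

Let us compare Main Theorem with the two known constructions.
\begin{thm}[\cite{Ue04}, see also \cite{Ue12}]\label{Uehara}
For every $N$, some rational elliptic surface has at least $N$ rational FM partners, no two of which are K-equivalent.
\end{thm}
\begin{thm}[\cite{Le15}]\label{Lesieutre}
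There are infinitely many pairwise non-isomorphic rational threefolds which are mutually D-equivalent. They are connected by flops.
\end{thm}
\noindent
Parts (i) and (ii) give the sharp form of Theorem \ref{Uehara} when the dimension is left free. Conversely, Theorem \ref{Uehara} shows that the number in (ii) has no bound in terms of the dimension. Theorem \ref{Lesieutre} shows that K-equivalence cannot be replaced by isomorphism in (ii) or (iii).

The set of FM partners is always countable \cite{AT09}. It is finite for surfaces (\cite{BM01}, \cite{Ka02}), and it lies in one K-equivalence class if $K_X$ or $-K_X$ is big \cite{Ka02}. Toda \cite{To06} studied FM partners through the Iitaka fibration of $\pm K_X$; see also \cite{LO}. In (ii) we assume nothing about $\pm K_X$, and we construct a fibration from the supports of the kernels instead. We then bound its generic fibers by an induction on Mori fiber spaces, modeled on the boundedness theorems for rationally connected Calabi--Yau pairs of Han--Jiang \cite{HJ} and Birkar \cite{BiS}.

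We do not prove finiteness up to K-equivalence for all varieties, which would include the case of Calabi--Yau manifolds. Sections 2 and 3 reduce that problem to a boundedness statement. Nor do we prove that rational connectedness is preserved by D-equivalence.

\paragraph{Notation and conventions.}
Varieties are defined over $\C$ unless a field is named, and equivalences are exact and linear over the ground field. A \emph{K-trivial variety} is a smooth projective geometrically connected variety whose canonical bundle is numerically trivial, hence of finite order $r$. A trivialization of $\omega^r$ defines its \emph{canonical cover}. Over an algebraically closed field, an equivalence between K-trivial varieties lifts to the canonical covers, uniquely up to a deck transformation (Theorem 4.5 and Lemma 4.3, \cite{BM17}).

Valuations are divisorial and normalized, and $a(v,X)$ is the log discrepancy. Let $f:X\dashrightarrow B$ be a dominant map of smooth projective varieties. A valuation $v$ of $\C(X)$ is \emph{vertical}, and \emph{lies over} $w$ with \emph{multiplicity} $m_v>0$, if $v|_{\C(B)}=m_vw$. We put $f^\sharp=\mu_*f'^*$, where $\mu:X'\to X$ and $f':X'\to B$ resolve $f$. When we apply Hodge theory over an algebraic closure $\overline k$ of $k=\C(B)$, we use an abstract isomorphism $\overline k\cong\C$.

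\section{A common fibration}
Let $X$ and $Y$ be smooth projective varieties. Call a closed subset of $X\times Y$ \emph{crepant} if $p_X^*K_X$ and $p_Y^*K_Y$ have the same degree on every curve in it. Transposes, finite unions and composites of crepant correspondences are crepant.

\begin{lem}\label{graph}
A birational map with crepant graph is a K-equivalence.
\end{lem}
\begin{proof}
On a resolution $V$ of the graph, $K_{V/X}-K_{V/Y}$ is numerically trivial. Its image on $X$ is anti-effective and its image on $Y$ is effective. So it vanishes by the negativity lemma.
\end{proof}

Let $\Phi:D(X)\to D(Y)$ be an equivalence with kernel $P$, and put $W=\Supp P$. Then $P\otimes p_X^*\omega_X\cong P\otimes p_Y^*\omega_Y$, the set $W$ is crepant, and both projections of $W$ are surjective with connected fibers (Chapter 6, \cite{Hu06}). We write $W_y\subset X$ for the fiber over $y\in Y$.

A \emph{crepant fibration} is a rational map $f:X\dashrightarrow B$ which restricts to a smooth projective morphism $X^\circ\to U$ with connected fibers between dense open sets, such that the closure of $X^\circ\times_UX^\circ$ is crepant. We freely shrink $U$ and change the smooth projective model $B$ of $k=\C(B)$. We say that $f$ is \emph{adapted} to $\Phi$ if, for small $U$, every $W_y$ which meets $X^\circ$ lies in one fiber of $X^\circ\to U$.

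The generic fiber $F$ of a crepant fibration is K-trivial. Let $r$ be the order of $\omega_F$, and let $\theta$ be a rational section of $\omega_X^r$ without zeros or poles on $F$. Then there is a $\Q$-divisor $\ell$ on a model of $B$ with
\begin{equation}\label{ell}
v(\dv\theta)=r\,m_v\,w(\ell)\qquad\text{for all $v$ over $w$.}
\end{equation}
Indeed, take an equidimensional model $X'\to B'$, with $X'$ normal and dominating $X$, and $B'$ smooth. This morphism is universally open, so $X'\times_{B'}X'$ is irreducible. Hence the pull-back of $\dv\theta$ is numerically trivial on every fiber. Being vertical, it is a pull-back from $B'$ by Zariski's lemma.

\begin{lem}\label{exist}
Given any family of equivalences $\Phi_i:D(X)\to D(X_i)$, there is a crepant fibration on $X$ adapted to each $\Phi_i$.
\end{lem}
\begin{proof}
For a finite set $I$ of indices, call two points of $X$ equivalent if they are joined by a chain of the connected sets $(W_i)_y$, $i\in I$. By Campana's quotient theorem (Theorem IV.4.16, \cite{Ko96}), there is a proper morphism $X^\circ\to U$ on a dense open subset of $X$ whose fibers are equivalence classes. We may assume that it is smooth. The irreducible variety $X^\circ\times_UX^\circ$ is covered by countably many crepant subsets, one for each length of chain, so it lies in one of them. Thus we get a crepant fibration adapted to $\Phi_i$ for $i\in I$. Choose $I$ with $\dim U$ minimal. Since the fibers are irreducible, adding an index to $I$ does not change the general fiber.
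\end{proof}

\begin{lem}\label{transfer}
Let $f:X\dashrightarrow B$ be a crepant fibration adapted to $\Phi$. Then $Y$ has a crepant fibration over $B$ with the following properties.
\begin{enumerate}
\item The closure of $X^\circ\times_UY^\circ$ is crepant.
\item The generic fibers $F$ and $F'$ are D-equivalent over $k$.
\item Some section $\theta'$ on $Y$ satisfies \eqref{ell} with the same $\ell$ as $\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $U$ affine and so small that $\theta$ trivializes $\omega^r_{X^\circ}$. Put $Y^\circ=\{y\mid W_y\subset X^\circ\}$. This set is open, and $X^\circ$ and $Y^\circ$ have the same inverse image $W^\circ$ in $W$. The kernel of $\Phi^{-1}$ also has support $W$. Hence $P^\circ=P|_{X^\circ\times Y^\circ}$ is an invertible kernel, and
$$
\OO(U)=\OO(X^\circ)\cong\operatorname{End}(P^\circ)\cong\OO(Y^\circ).
$$
This defines $g:Y^\circ\to U$ with $gp_Y=fp_X$ on $W^\circ$, and the equivalence $D(X^\circ)\to D(Y^\circ)$ is $\OO(U)$-linear. The morphism $g$ is proper, because $W^\circ$ is proper over $U$ and surjects onto $Y^\circ$. Also $g_*\OO_{Y^\circ}=\OO_U$. Composing with $W$ shows that $X^\circ\times_UY^\circ$ and $Y^\circ\times_UY^\circ$ have crepant closures. Tensoring all Hom groups with $k$ over $\OO(U)$ gives (ii).

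The isomorphism $P\otimes p_X^*\omega_X^r\cong P\otimes p_Y^*\omega_Y^r$ identifies $H^0(X^\circ,\omega_X^r)$ with $H^0(Y^\circ,\omega_Y^r)$ in the same way. It takes $\theta$ to a nowhere vanishing section $\theta'$. Choose a component of $W$ which dominates $X$, and a cohomology sheaf of $P$ whose support contains it. Pull this sheaf back to the normalization of the component and remove the torsion. The result is locally free in codimension one, so the above isomorphism gives $p_X^*\dv\theta=p_Y^*\dv\theta'$ there. As the component dominates $B$, (iii) follows.
\end{proof}

By Lemma \ref{graph} and Lemma \ref{transfer} (i), \emph{two FM partners of $X$ obtained in this way are K-equivalent as soon as their generic fibers are birational over $k$.}

Let $F$ be any K-trivial variety over $k$, and $\theta$ an $r$-canonical form of the function field of $F$ over $\C$, without zeros or poles on $F$. Following \cite{MN15}, define the \emph{weight} of a vertical valuation by
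$$
\wt(v)=\frac{1+\ord_v(\theta)/r}{m_v},
$$
where $\ord_v$ is computed on a model on which $v$ is a divisor. The minimum of the weights over $w$ is attained by a component of the fiber of any simple normal crossing (snc) model. We call $v$ \emph{minimal} if it attains this minimum. This notion is birational over $k$ and does not depend on $\theta$.

The proof of the next lemma adapts to correspondences the way multiplicities are compared with Euler characteristics in \cite{ELW15}.

\begin{lem}\label{reduction}
Let $F$ and $F'$ be D-equivalent K-trivial varieties over $k$, and $D$ a prime divisor on $B$. Suppose that $F$ extends to a smooth projective family over the generic point of $D$. Then $F'$ has a minimal valuation over $D$ of multiplicity one.
\end{lem}
\begin{proof}
A valuation of multiplicity one is centered on a component of multiplicity one of an snc model, and this component has no larger weight. So the assertion concerns only the components of an snc model. Cutting by a general curve, we may assume that $B$ is a curve and $D=\{0\}$.

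Next we pass to canonical covers. That of $F$ can be chosen with smooth reduction at $0$. Galois conjugation changes a lift of the equivalence by a character with values in the deck group. After twisting the canonical cover of $F'$ by this character, the isomorphism class of the lifted kernel is invariant. This kernel is simple and has no negative self-extensions, and $\operatorname{Br}k=0$, so it descends to $k$. Extending a valuation to a cover preserves its weight and does not decrease its multiplicity. We may therefore assume that $r=1$.

Shrink $B$ around $0$. Let $\mathcal X\to B$ be a smooth model of $F$, and $g:\mathcal Y\to B$ an snc model of $F'$ with $\mathcal Y_0=\sum m_EE$. Put $R=\sum E$ and $d=\dim F$. Since $R^1g_*\omega_{\mathcal Y}$ is torsion free \cite{Ko86}, the line bundle $g_*\omega_{\mathcal Y}(R)$ surjects onto $H^0(R,\omega_R)\supset\bigoplus_EH^{d,0}(E)$. Hence at most one component has $H^{d,0}(E)\ne0$. A local generator of $g_*\omega_{\mathcal Y}(R)$ has a pole along such a component, which is therefore minimal.

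Extend the kernels of the equivalence and of its inverse to perfect complexes $P$ and $Q$ on the smooth variety $\mathcal X\times_B\mathcal Y$. The class of their convolution over $B$ differs from that of the diagonal by classes supported on fibers. Such classes restrict to zero in $K_0(\mathcal X_0\times\mathcal X_0)$. The sheaf $\OO_{\mathcal Y_0}$ has a filtration whose quotients are line bundles $L_{E,j}$ on $E$, for $1\le j\le m_E$. Base change gives
$$
[\OO_{\rm diag}]=\sum_E\sum_{j=1}^{m_E}[Q_E\circ(L_{E,j}\otimes P_E)]
\qquad\text{in }K_0(\mathcal X_0\times\mathcal X_0),
$$
where $P_E$ and $Q_E$ are the derived restrictions to $\mathcal X_0\times E$.

Let both sides act on the line $H^{d,0}(\mathcal X_0)$. Cohomological transforms preserve the difference $p-q$ of Hodge types. So $P_E$ maps this line to $H^{d,0}(E)$, on which line bundles act trivially. We obtain $1=\sum m_E\lambda_E$, where $\lambda_E$ is the eigenvalue of $Q_E\circ P_E$. Each $\lambda_E$ is an algebraic integer, because $Q_E\circ P_E$ preserves the lattice given by topological K-theory (\S2, \cite{AT14}). Also $\lambda_E=0$ if $H^{d,0}(E)=0$. Thus a component with $H^{d,0}(E)\neq0$ exists and satisfies $m_E\lambda_E=1$. It has $m_E=1$.
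\end{proof}

\section{Generic fibers of bounded degree}
\begin{prop}\label{finite}
Let $F_0,F_1,\ldots$ be mutually D-equivalent K-trivial varieties over $k=\C(B)$. Suppose that they are birational over $k$ to projective subvarieties of bounded degree. Then infinitely many of them are birational to each other over $k$.
\end{prop}
\begin{proof}
We pass to subsequences and renumber without comment. Put $d=\dim F_i$.

\paragraph{Step 1.}
The subvarieties give $k$-points $t_i$ of a Hilbert scheme of finite type. We may assume that they lie in a smooth geometrically irreducible $k$-variety $T$, and that every dense open subset of $T$ contains almost all of them. After shrinking $T$, resolve the universal family fiberwise. A smooth projective family has a relative good minimal model if one fiber has a good minimal model (Theorem 1.2, \cite{HMX18}). Apply this after spreading out over $\C$, and shrink again. We get a flat family $\mathcal V\to T$ with a relatively ample line bundle, whose fibers are terminal with torsion canonical divisor. Its polarized fiber $(V_i,L_i)$ at $t_i$ is birational to $F_i$ over $k$.

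\paragraph{Step 2.}
We show that almost all $(V_i,L_i)$ are isomorphic over $\overline k\cong\C$. For a smooth projective $d$-fold $Z$, let $H_{\rm tr}(Z)$ be the integral part, modulo torsion, of the smallest rational Hodge substructure of $H^d(Z)$ containing $H^{d,0}$. It consists of primitive classes. Together with its intersection form, it is a birational invariant.

Consider the cohomological transform of an equivalence between the canonical covers $\widetilde F_0$ and $\widetilde F_i$. Its components which change the degree kill $H^{d,0}$, and hence kill $H_{\rm tr}$. As it preserves the Mukai pairing, it induces a Hodge isometry $H_{\rm tr}(\widetilde F_0)_\Q\to H_{\rm tr}(\widetilde F_i)_\Q$. The denominators divide an integer $e$ depending only on $d$, since this is true of Mukai vectors.

Shrink $T$ so that the index one covers of the $\mathcal V_t$ have resolutions $Z_t$ in a smooth projective family. For every $t=t_i$, we have found a morphism of integral Hodge structures
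$$
H_{\rm tr}(\widetilde F_0)\to H^d_{\rm prim}(Z_t,\Z)/{\rm torsion}
$$
which multiplies the intersection form by $e^2$. These are Hodge classes of fixed norm in a polarized variation of Hodge structure. The space of such classes is algebraic and finite over $T$ \cite{CDK95}. So a component containing some of our classes dominates $T$, and the line $H^{d,0}(Z_t)$ is locally constant.

The moduli b-divisor of $\mathcal V\to T$ is given by the canonical extension of this line bundle, so it is numerically trivial. By Theorem 3.3 of \cite{Am05}, after a generically finite base change the family is generically pulled back from one with big moduli b-divisor, compatibly with moduli b-divisors. The base of that family must be a point. Thus we may assume that the $V_i$ are geometrically isomorphic to $V_0$, in such a way that the $L_i$ are algebraically equivalent to $L_0$.

The group $G=\Aut(V_0,L_0)$ is finite, because $V_0$ is not uniruled. The group $\Aut^0V_0$ is an abelian variety of the same dimension as $\Pic^0V_0$ (Theorem 8.3, \cite{Ka85}). Hence $g\mapsto g^*L_0\otimes L_0^{-1}$ maps it onto $\Pic^0V_0$, which completes this step.

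\paragraph{Step 3.}
Now $V_i$ is the twist of $V_0$ by a $G$-torsor $I_i$ over $k$. Choose a dense open set $U\subset B$ over which $F_0$ extends to a smooth projective family, $V_0$ extends to a flat family with terminal fibers and torsion relative canonical divisor, and $G$ extends to a finite \'etale group acting faithfully on each fiber.

Suppose that the inertia of $I_i$ along a prime divisor $D=(t=0)$ of $U$ has order $m$. Work \'etale locally at a general point of $D$. Then $V_i$ is birational to $\mathcal W/\mu_m$, where $\mathcal W$ is the base change of the model of $V_0$ by $t=s^m$, and $\mu_m$ acts faithfully on the divisor $\mathcal W_0=(s=0)$. The pair $(\mathcal W,\mathcal W_0)$ is plt by inversion of adjunction, so $\mathcal W_0$ is the only minimal valuation upstairs. Hence its image is the only minimal valuation of $F_i$ over $D$. The quotient map is unramified along $\mathcal W_0$, so this image has multiplicity $m$. Lemma \ref{reduction} gives $m=1$.

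By purity, every $I_i$ extends to a $G$-torsor over $U$. There are finitely many of these, because $\pi_1(U)$ is finitely generated.
\end{proof}

\section{A boundedness criterion}
We use generalized pairs and their minimal model program (MMP) as in \S4 of \cite{BZ16}. Besides the boundedness of $\epsilon$-lc Fano varieties \cite{Bi21}, we need the following results.

\begin{thm}\label{known}
Fix positive integers $n$, $q$ and $c$. In {\rm (i)} and {\rm (ii)}, let $(Y,\Theta)$ be a projective generalized $\frac1q$-lc pair of dimension $n$, and let $h:Y\to Z$ be a contraction such that $K_Y+\Theta\sim_\Q h^*L$ and $-K_Y$ is big over $Z$.
\begin{enumerate}
\item
{\rm (Proposition 3.3, \cite{HJ}, after \cite{FM20}; Theorems 1.1 and 9.3, \cite{BiS}.)}
Suppose that $q$ times the boundary part is integral and $q$ times the nef part is b-Cartier. Then, for some $q'=q'(n,q)$, the canonical bundle formula can be written
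$$
q'(K_Y+\Theta)\sim q'h^*(K_Z+\Delta_Z+M_Z),
$$
where $q'$ times the moduli part is b-nef and b-Cartier, and the discriminant $\Delta_Z$ has coefficients in $[0,1-1/q']$.
\item
{\rm (Theorem 2.2, \cite{Bi18}; Theorem 3.1, \cite{HJ}.)}
Suppose that $A$ is very ample on $Z$, $A^{\dim Z}\le c$, and $A-L$ is ample. Then $Y$ has a very ample divisor $H$ such that $H-h^*A$ is ample and $H^n$ is bounded in terms of $n,q,c$.
\item
{\rm (Descent of nef divisors; Theorem 1.2, \cite{BiV}.)}
Let $(Z,\Delta+M_1+M_2)$ be a projective generalized lc pair of dimension $n$, with $q\Delta$ integral and each $qM_j$ nef and Cartier. Suppose that $K_Z+\Delta+M_1+M_2$ is big of volume at most $c$. Then there is an snc pair $(\overline Z,\overline\Sigma)$ in a bounded family, with $\overline Z$ birational to $Z$, such that $\overline\Sigma$ contains the transform of $\Supp\Delta$ and all divisors exceptional over $Z$, and each $M_j$ descends to a divisor of bounded degree on $\overline Z$.
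\end{enumerate}
\end{thm}
\noindent
In (i), the bound on $\Delta_Z$ shows that fibers over codimension one points have multiplicities at most $q'$. After enlarging $q'$, we may thus assume that $q'\Delta_Z$ is integral.

Let $q\ge2$. By a \emph{$q$-pair} $(Y,\Gamma)$ we mean a smooth projective variety $Y$ with $\Gamma=\Delta+M$, where $\Delta$ is snc with coefficients in $[0,1)$, $M$ is nef, and $q\Delta$ and $qM$ are integral. On a log resolution $\mu:Y''\to Y$, let $\Gamma_{Y''}$ be the sum of the strict transform of $\Delta$, of $\mu^*M$, and of all exceptional divisors with coefficient $1-1/q$. Then
\begin{equation}\label{higher}
K_{Y''}+t\Gamma_{Y''}-\mu^*(K_Y+t\Gamma)\ \text{ is effective and exceptional for }0\le t\le1.
\end{equation}
On any other normal projective model of $Y$, we define $\Gamma$ by pushing forward.

\begin{prop}\label{bounded}
Fix $n$, $q$ and $\delta>0$. Let $(Y,\Gamma)$ be a $q$-pair of dimension $n$ such that
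\begin{itemize}
\item[\rm(a)] $K_Y+\Gamma$ is pseudo-effective;
\item[\rm(b)] $\LL+\delta(K_Y+\Gamma)$ is not pseudo-effective for any invertible subsheaf $\LL\subset\Omega_Y^p$ with $p\ge1$.
\end{itemize}
Then $Y$ has a normal projective model $Y^\flat$ with a very ample divisor $H$ such that $H^n$ and $\Gamma_{Y^\flat}\cdot H^{n-1}$ are bounded in terms of $n,q,\delta$.
\end{prop}
\begin{proof}
We use induction on $n$.

\paragraph{Step 1.}
Let $t$ be the least number such that $K_Y+t\Gamma$ is pseudo-effective. By (a), and (b) for $\LL=\omega_Y$, we have $\delta/(1+\delta)<t\le1$. For $t/2\le s<t$, an MMP for $K_Y+s\Gamma$ ends with a Mori fiber space $Y'\to Z_0$. Its general fiber $V$ is a $\frac1q$-lc Fano variety, so it lies in a bounded family. We have $K_V+t_s\Gamma_{Y'}|_V\equiv0$ for some $t_s\in(s,t]$. Taking degrees on $V$, we see that $t_s$ lies in a finite set of rational numbers depending only on $n,q,\delta$. So $t_s=t$ for $s$ close to $t$, and we fix such a Mori fiber space. If $Z_0$ is a point, take $Y^\flat=Y'$. Assume that $\dim Z_0>0$.

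\paragraph{Step 2.}
Add a fixed principal $\Q$-divisor to $K+t\Gamma$ on every model of $Y$, so that the resulting divisor $D$ has no horizontal component on $Y'$. Let $Z$ be any smooth projective model of $Z_0$, and take a log resolution $Y''\to Y$ which maps to $Y'$ and to $Z$. Let $\Xi$ be the sum of the horizontal prime divisors on $Y''$ which are exceptional over $Y'$. We may assume that $\Xi$ and the boundary together are snc. On the generic fiber, $D_{Y''}$ is pseudo-effective and exceptional over $Y'$. So its horizontal part is effective and supported on $\Xi$.

For a prime divisor $P$ on $Z$, put
$$
\lambda(P)=\min_E\frac{\operatorname{coeff}_ED_{Y''}}{m_E},\qquad L_Z=\sum_P\lambda(P)P,
$$
where $E$ runs through the prime divisors on $Y''$ over $P$. By \eqref{higher}, the number $\lambda(P)$ depends only on the valuation $P$.

The generalized pair $(Y'',t\Gamma_{Y''}+\frac1{2q}\Xi)$ is $\frac1{2q}$-lc. The divisor $t\Gamma_{Y''}+\frac1{2q}\Xi$ is big over $Z$, because $\Gamma_{Y''}$ is pseudo-effective and $\Gamma_{Y'}$ is ample over $Z_0$. So the pair has a good minimal model $Y^m$ over $Z$ (Lemma 4.4, \cite{BZ16}), and the MMP contracts $\Xi$. We get morphisms
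$$
Y^m\stackrel{h}{\longrightarrow}Z^m\stackrel{\pi}{\longrightarrow}Z,\qquad D_{Y^m}=h^*L^m,
$$
where $\pi$ is birational and $L^m$ is $\pi$-ample. The negativity lemma gives $\pi_*L^m=L_Z$. In particular $L_Z$ is pseudo-effective.

Apply Theorem \ref{known} (i) to $(Y^m,t\Gamma_{Y^m})\to Z^m$ and push forward to $Z$. We obtain
$$
L_Z\sim_\Q K_Z+\Delta(Z)+M(Z),
$$
where $\Delta(Z)$ has coefficients in $\frac1{q'}\Z\cap[0,1)$ and $q'M(Z)$ is integral, for a bounded $q'\ge2$. On a common resolution, $D_{Y^m}$ and $D_{Y'}$ differ by the pull-back of a divisor on a model of $Z$. Such a change adds that divisor to the discriminant and leaves the moduli part unchanged. Therefore the moduli b-divisor is that of $Y'\to Z_0$, up to $\Q$-linear equivalence, and the coefficient of $\Delta(Z)$ at $P$ depends only on the valuation $P$.

\paragraph{Step 3.}
Choose $Z$ so that the moduli b-divisor descends to it and every vertical prime divisor of $Y$ lies over a divisor of $Z$. After a further log resolution, $\Delta(Z)$ is snc. Then $\Gamma_Z=\Delta(Z)+M(Z)$ makes $Z$ a $q'$-pair satisfying (a).

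Let $g:Y\dashrightarrow Z$ be the induced map. The definition of $\lambda$ gives $D_Y\ge g^\sharp L_Z$. So $K_Y+\Gamma-g^\sharp(K_Z+\Gamma_Z)$ is pseudo-effective. An inclusion $\LL\subset\Omega^p_Z$ gives an inclusion $g^\sharp\LL\subset\Omega^p_Y$. Hence $(Z,\Gamma_Z)$ satisfies (b) with the same $\delta$, and induction gives a model $(Z^\flat,H_Z)$.

\paragraph{Step 4.}
Take a log resolution $Z''\to Z$ which maps to $Z^\flat$. The divisor $K_{Z''}+(\Gamma_Z)_{Z''}+H_Z$ is big. Its volume is bounded, since its image on $Z^\flat$ has bounded degree. Theorem \ref{known} (iii) gives a bounded snc pair $(\overline Z,\overline\Sigma)$ to which the moduli b-divisor descends with bounded degree. The divisor $\overline\Sigma$ contains the transform of $\Delta(Z)$ and all divisors exceptional over $Z$, so it contains $\Supp\Delta(\overline Z)$. It follows that $(\overline Z,\Delta(\overline Z)+M(\overline Z))$ is generalized $\frac1{q'}$-lc. Nef line bundles of bounded degree on a bounded family of smooth varieties are bounded. Thus there is a very ample $A$ on $\overline Z$, of bounded degree, with $A-L_{\overline Z}$ ample.

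Now carry out Step 2 over $\overline Z$. By the negativity lemma, $E=\pi^*L_{\overline Z}-L^m$ is effective. Put $\Theta=t\Gamma_{Y^m}+h^*E$. Then $K_{Y^m}+\Theta\sim_\Q(\pi h)^*L_{\overline Z}$, and the induced generalized pair on the base is $(\overline Z,\Delta(\overline Z)+M(\overline Z))$. By the definition of the discriminant, vertical valuations have log discrepancy at least $1/q'$ for $(Y^m,\Theta)$. Horizontal ones have log discrepancy at least $1/(2q)$. So Theorem \ref{known} (ii) applies to $Y^m\to\overline Z$ and gives a very ample $H$ of bounded degree. The divisor $H-K_{Y^m}-t\Gamma_{Y^m}$ is pseudo-effective, so the degree of $\Gamma_{Y^m}$ is bounded too. Take $Y^\flat=Y^m$.
\end{proof}

\section{The proof of Main Theorem}
\begin{proof}[Proof of {\rm (i)}]
For $N=1$ take $\PP^1$. Suppose that $s=N-1\ge1$. Let $S\to\PP^1$ be the surface $S(5)$ of \cite{Ue04}. It has one multiple fiber, of type ${}_5I_0$ over a point $t_0$, and its Jacobian has singular fibers $III^*$, $I_2$, $I_1$. Its class $\xi$ in the Weil--Ch\^atelet group has order $5$. By \cite{Ue04}, the surfaces $J^b(S)$ corresponding to $b\xi$, with $5\nmid b$, are rational FM partners of $S$. Each is isomorphic to $S$ or to $T=J^2(S)$. An isomorphism $S\cong T$ would induce the identity on $\PP^1$ and $\pm1$ on the Jacobian, which is impossible because $2\xi\ne\pm\xi$.

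The varieties $X_a=S^{s-a}\times T^a$, for $0\le a\le s$, are rational and mutually D-equivalent. Their anticanonical divisors are pull-backs of one ample $\Q$-divisor on $B=(\PP^1)^s$. The generic fiber of $X_0\to B$ is a product $F=\prod C_j$ of genus one curves over $k=\C(t_1,\ldots,t_s)$. The $j$-invariants of their Jacobians $E_j$ are algebraically independent. So over $\overline k$ the $E_j$ are pairwise non-isogenous and have endomorphism ring $\Z$.

A K-equivalence $X_a\dashrightarrow X_{a'}$ is an isomorphism in codimension one. Through the anticanonical rings it induces an automorphism of $B$, which permutes the factors $\PP^1$, and an isomorphism of generic fibers over it. The latter is a product of isomorphisms between the corresponding curves. Specializing all variables but one, we see that the corresponding elliptic surfaces are isomorphic. Hence $a=a'$.

Let $Y$ be any FM partner of $X_0$. Each $W_y$ is connected and $K_{X_0}$ is numerically trivial on it, so it lies in a fiber of $X_0\to B$. Thus Lemma \ref{transfer} gives a generic fiber $F'$ of $Y$ which is D-equivalent to $F$. Over $\overline k$, the variety $F'$ is abelian and isogenous to $\prod E_j$ \cite{PS11}. Conjugation by the equivalence embeds $\Pic^0F'$ in $\prod(E_j\times\widehat E_j)$ (Chapter 9, \cite{Hu06}), necessarily as a product of elliptic curves, one in each factor. The autoequivalences of $E_j$ act through $SL_2(\Z)$, transitively on the elliptic subgroups of $E_j\times\widehat E_j$. After composing with a product of such autoequivalences, the equivalence takes $\Pic^0F'$ to $\Pic^0F$. The image of a point sheaf is then invariant under $\Pic^0F$, so it has finite support. The equivalence is therefore induced by an isomorphism, up to a line bundle and a shift (Lemma 4.5 and Corollary 5.23, \cite{Hu06}).

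Consequently the original equivalence identifies $F'_{\overline k}$ with the moduli space of sheaves $V_1\boxtimes\cdots\boxtimes V_s$, where $V_j$ is stable on $C_j$ of fixed coprime rank and degree $b_j$. Taking determinants gives a Galois equivariant isomorphism, so $F'\cong\prod\Pic^{b_j}C_j$ over $k$. If $5\mid b_j$, then $F'$ has smooth reduction along $t_j=t_0$, while every valuation of $F$ over this divisor has multiplicity divisible by $5$. This contradicts Lemma \ref{reduction}. Hence $Y$ is birational over $B$ to $X'=\prod J^{b_j}(S)$, which is isomorphic to some $X_a$. The set $X_0\times_BX'$ is crepant. By Lemmas \ref{transfer} and \ref{graph}, $Y$ is K-equivalent to $X'$.
\end{proof}

\begin{proof}[Proof of {\rm (ii)}]
Suppose that $X_0,X_1,\ldots$ are rationally connected, mutually D-equivalent and pairwise not K-equivalent, of dimension $n$. Section 2 gives crepant fibrations $f_i:X_i\dashrightarrow B$ and forms $\theta_i$ with a common $\ell$. The generic fibers $F_i$ are mutually D-equivalent and pairwise not birational over $k$. Note that $\dim B>0$, since $K_{X_0}\not\equiv0$. By Proposition \ref{finite}, it suffices to find models of bounded degree for infinitely many $F_i$.

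\paragraph{Step 1.}
Let $\Lambda_i$ be the finite set of prime divisors on $B$ over which $X_i$ has no prime divisor.

\begin{cla}\label{vertical}
For a suitable model $B$, every vertical prime divisor of every $X_i$ lies over a divisor of $B$, with multiplicity bounded independently of $i$. The degrees of the members of $\Lambda_i$ are also bounded independently of $i$.
\end{cla}

For a valuation $w$ of $k$, put $\alpha_i(w)=\min a(v,X_i)/m_v$, where $v$ lies over $w$. By \eqref{ell}, the minimal weight of $\theta_i$ over $w$ is $\alpha_i(w)+w(\ell)$. The numbers $1-\alpha_0(w)$ are the coefficients of the discriminant b-divisor of $f_0$. By Theorem 0.2 of \cite{Am04}, we can therefore choose $B$ and a $\Q$-divisor $\Delta$ on it such that $\alpha_0$ is the log discrepancy function of $(B,\Delta)$. We may assume that $\ell$ is a divisor on $B$. We may also assume that $X_0^\circ\to U$ is defined over $U=B\setminus\Sigma$, where $\Sigma\supset\Supp\Delta$ is an snc divisor.

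Let $\nu_i$ be the push-forward of the measure $|\theta_i|^{2/r}$ to $B$. Fix a rational top form $\beta$ on $B$, and write $\theta_i=(\eta_i\wedge\beta)^r$, where $\eta_i$ is a volume form on a canonical cover $\widetilde F_i$. A lift of the equivalence to $\overline k$ acts on Hodge cohomology and takes $\eta_0$ to $c_i\eta_i$, with $c_i\in\overline k{}^*$. Since the lift is unique up to a deck transformation, $u_i=c_i^{-r}$ lies in $k$. On a general complex fiber the cohomological transform is real and preserves the Mukai pairing, so it preserves the $L^2$-norm of a top form. Therefore $\nu_i=|u_i|^{2/r}\nu_0$.

Realize $w$ as a divisor with local equation $t$. A computation on an snc model shows that $|t|^{-2c}$ is $\nu_i$-integrable near a general point of $w$ exactly when $c$ is less than the minimal weight of $\theta_i$ over $w$. Hence $\alpha_i(w)=\alpha_0(w)+w(u_i)/r$. In other words, $\alpha_i$ is the log discrepancy function of
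$$
(B,\Delta_i),\qquad \Delta_i=\Delta-\tfrac1r\dv u_i.
$$

Let $D\not\subset\Sigma$ be a prime divisor. By Lemma \ref{reduction}, $\alpha_i(D)=a(v,X_i)$ for some $v$ over $D$. So the coefficient of $D$ in $\Delta_i$ is an integer $\le0$. If it is zero, then $v$ is a divisor on $X_i$, and $D\notin\Lambda_i$. The coefficients along $\Sigma$ are less than $1$ and have bounded denominators. Thus $\Delta_i\le(1-\epsilon)\Sigma$ for a fixed $0<\epsilon<1$. As $\Delta_i\equiv\Delta$, the negative part of $\Delta_i$ has bounded degree. This bounds the degrees of the members of $\Lambda_i$.

If a prime divisor $E$ on $X_i$ lies over $w$, then
$$
1/m_E\ \ge\ \alpha_i(w)\ \ge\ a(w,B,(1-\epsilon)\Sigma)\ \ge\ \epsilon.
$$
So $m_E\le1/\epsilon$. A klt pair has finitely many exceptional divisors of log discrepancy at most one (Proposition 2.36, \cite{KM98}). Blow up $B$ over $\Sigma$ so that those of $(B,(1-\epsilon)\Sigma)$ all appear. This proves Claim \ref{vertical}.

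\paragraph{Step 2.}
The members of the $\Lambda_i$ lie in finitely many numerical classes. Passing to a subsequence, we may assume that their span $\Lambda\subset N^1(B)_\R$ does not depend on $i$. Let $\mathcal C$ be the closure of the sum of $\Lambda$ and the effective cone. For a vertical $\R$-divisor $V$ on $X_i$, put
$$
G(V)=\sum_{D\notin\Lambda_i}\Bigl(\min_{E}\frac{\operatorname{coeff}_EV}{m_E}\Bigr)D,
$$
where $E$ runs through the prime divisors on $X_i$ over $D$. By Claim \ref{vertical}, $f_i^\sharp G(V)\le V$ and $f_i^\sharp\Lambda=0$.

\begin{cla}\label{descent}
If $V$ is pseudo-effective, then $G(V)\in\mathcal C$.
\end{cla}

Choose a positive current $[V]+dd^c\varphi$. Shrink $U$ so that $X_i^\circ\to U$ is smooth and proper and $X_i^\circ$ misses $V$. Then $\varphi$ is plurisubharmonic on $X_i^\circ$, so it is the pull-back of a plurisubharmonic function $\psi$ on $U$. Let $D=(t=0)$ be a prime divisor outside $U$.

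Suppose that $D\notin\Lambda_i$. Let $\gamma$ be its coefficient in $G(V)$, attained by $E=(z=0)$. Near a general point of $E$ we may take $t=z^{m_E}$, and $\varphi+m_E\gamma\log|z|$ is bounded above. Hence $\psi+\gamma\log|t|$ is bounded above near a general point of $D$. For $D\in\Lambda_i$, the same argument on a resolution of $f_i$ gives this bound for some real $\gamma$. By the extension theorems for plurisubharmonic functions, $[G(V)+c\sum_{D\in\Lambda_i}D]+dd^c\psi$ is a positive current on $B$ for large $c$. This proves Claim \ref{descent}.

It follows that $\mathcal C$ is the inverse image under $f_i^\sharp$ of the pseudo-effective cone of $X_i$. In particular, $\mathcal C\cap(-\mathcal C)=\ker f_i^\sharp$ is a rational subspace, independent of $i$.

\paragraph{Step 3.}
We bound the torsion which can occur on the fibers.

\begin{cla}\label{torsion}
There is an integer $e>0$, independent of $i$, such that $\LL^e$ is trivial for every pseudo-effective invertible subsheaf $\LL\subset\Omega^j_F$ on $F=(F_i)_{\overline k}$, for any $j\ge0$.
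\end{cla}

The bundle $\Omega_F^j$ is semistable of slope zero, so $\LL\equiv0$. Then $[\LL]-1$ is torsion in $K^0_{\rm top}(F)$, a group which does not depend on $i$ \cite{AT14}. Hence a fixed power of $\LL$ lies in $\Pic^0F$. The pull-back of $\Omega^j_F$ by an orbit map of the abelian variety $\Aut^0F$ is trivial. Using a general orbit, we see that the pull-back of $\LL$ is trivial too. So the above power lies in the kernel of the isogeny $\Pic^0F\to\Pic^0(\Aut^0F)$. It remains to bound the degree of this isogeny.

Put $\mathcal G=\Aut^0F\times\Pic^0F$. The square of the degree is, up to sign, the discriminant of the quadratic form $(\gamma,\eta)\mapsto\eta(\gamma)$ on
$$
H_1(\mathcal G,\Z)=H_1(\Aut^0F,\Z)\oplus H^1(F,\Z).
$$
An equivalence identifies the groups $\mathcal G$ by conjugation (\cite{Ro11}, see also \cite{PS11}). It thus identifies the universal kernels on $\mathcal G\times F\times F$, up to a line bundle from $\mathcal G$. The K\"unneth component in $H^1(\mathcal G)$ of the Mukai vector of this kernel is not affected by such a line bundle. It makes $(\gamma,\eta)$ act on $H^*(F,\Q)$ as the sum, up to fixed signs, of contraction with $\gamma$ and cup product with $\eta$. The square of this operator is $\pm\eta(\gamma)$. So the quadratic form does not depend on $i$, which proves Claim \ref{torsion}.

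\paragraph{Step 4.}
Fix a very ample divisor $A$ on $B$ with $A\pm\ell$ ample, and put $H_i=f_i^\sharp A$.

\begin{cla}\label{uniform}
There is $\delta>0$ such that $\LL+2\delta H_i$ is not pseudo-effective for any $i$ and any invertible subsheaf $\LL\subset\Omega^p_{X_i}$ with $p\ge1$.
\end{cla}

Suppose that $\LL+\tau H_i$ is pseudo-effective, with $0<\tau\le1/e$. The restriction of $\Omega^p_{X_i}$ to $F_i$ is filtered by copies of the $\Omega^j_{F_i}$. By Claim \ref{torsion}, $e\LL$ is linearly equivalent to a vertical divisor $V$. Put $G=G(V)$. Its denominators are bounded by Claim \ref{vertical}. Claim \ref{descent} gives $G+e\tau A\in\mathcal C$, and so $G+A\in\mathcal C$. On the other hand, $\LL$ has negative degree on a general very free rational curve, so it is not pseudo-effective. Hence $G\notin\mathcal C$.

To bound $G$ from above, let $f':Y_i\to B$ be a resolution of $f_i$, and take a general member $\Gamma$ of $|f'^*A|$. By \eqref{ell}, $K_{Y_i}\sim_\Q f'^*\ell+K_{Y_i/X_i}$, so $K_{Y_i}+\Gamma$ is pseudo-effective. By a theorem of Campana and P\u aun \cite{CP19}, every torsion free quotient of a tensor power of $\Omega^1_{Y_i}(\log\Gamma)$ then has pseudo-effective determinant. Apply this to the quotient of $\Omega^p_{Y_i}(\log\Gamma)$ by the saturation of $\LL$, and push forward to $X_i$. We find that $\binom{n-1}{p-1}(K_{X_i}+H_i)-\LL$ is pseudo-effective, and hence so is $2^nH_i-\LL$. Thus $2^neA-G\in\mathcal C$.

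Modulo $\mathcal C\cap(-\mathcal C)$, the class of $G$ now lies in a fixed bounded subset of a fixed lattice. So it has finitely many possible values, all outside the closed cone $\mathcal C$. Since $G+e\tau A\in\mathcal C$, the number $\tau$ is bounded away from zero. This proves Claim \ref{uniform}.

\paragraph{Step 5.}
Regard $(Y_i,f'^*A)$ as a $2$-pair with nef part $f'^*A$. It satisfies (a) of Proposition \ref{bounded}. Pushing forward to $X_i$ and using Claim \ref{uniform}, we see that it satisfies (b). So $X_i$ has a projective model of bounded degree on which the transforms of the general members of $|A|$ have bounded degree. The closure of a general fiber of $f_i$ is a component of an intersection of $\dim B$ such transforms. Its degree is bounded by B\'ezout's theorem. The same then holds for the closure of the generic fiber over $k$, and this contradicts Proposition \ref{finite}.
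\end{proof}

\begin{proof}[Proof of {\rm (iii)}]
If $K_X\equiv0$, every FM partner has numerically trivial canonical divisor, and Lemma \ref{graph} applies to every birational map between partners. Suppose that $K_X\not\equiv0$. Then the generic fibers $F_i$ given by Section 2 have dimension $d\le2$. By Proposition \ref{finite}, it suffices to find models of bounded degree over $k$. We may assume that $d>0$.

The numerical Grothendieck groups of the $F_i$ over $k$, with their Euler forms, are isomorphic. Let $\iota_i$ be the least positive degree of a zero-cycle on $F_i$. For $d=1$, the discriminant is $\iota_i^2$. So $\iota_i$ is constant, and a divisor of degree $3\iota_i$ gives the required embedding.

For $d=2$, the discriminant is $\pm\iota_i^2\operatorname{disc}\Num(F_i)$, where $\Num(F_i)$ is the lattice of numerical classes of line bundles over $k$. So $\iota_i$ is bounded, and these lattices fall into finitely many isomorphism classes. Thus $F_i$ has a class $h_i$ with $h_i^2$ positive and bounded.

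If $F_i$ is geometrically abelian or bielliptic, one of $\pm h_i$ is ample. Suppose that it is a K3 or an Enriques surface. Over $\overline k$, the orbit of $h_i$ under $\pm1$ and the reflections in $(-2)$-curves contains a unique nef class $h_i'$, which is therefore Galois invariant. The class $2h'_i$ lifts to an invariant element of the geometric Picard group. Its Brauer obstruction is killed by $\iota_i$, so $2\iota_ih_i'$ comes from a line bundle over $k$.

In every case we have a nef and big line bundle $L_i$ on $F_i$ with $L_i^2$ bounded. By Reider's theorem, $|5L_i|$ is birational onto a surface of degree at most $25L_i^2$.
\end{proof}

\end{document}
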